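# The Bloch–Kato conjecture in analytic rank zero for symplectic automorphic Galois representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Pi$ be a regular algebraic cuspidal representation of $\mathrm{GL}_{2n}$ of symplectic type over a totally real field. We prove that if $L(\frac12,\Pi)\ne0$, then the Bloch–Kato Selmer group of its $\ell$-adic Galois representation vanishes. We assume that the residual image is large and that $\Pi$ descends to a definite orthogonal group. The rank, the weight, the totally real field and the local behaviour at $\ell$ are arbitrary.

## 1. Introduction

Let $F$ be a totally real field of degree $d$ with absolute Galois group $\Gamma_F$, and let $n\ge2$. Let $\Pi$ be a regular algebraic cuspidal representation of $\mathrm{GL}_{2n}(\mathbb A_F)$ of symplectic type, meaning that $L(s,\Pi,\wedge^2)$ has a pole at $s=1$. Fix a prime $\ell$ and identify $\mathbb C$ with $\overline{\mathbb Q}_\ell$. Let
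$$\rho=\rho_\Pi:\Gamma_F\to \mathrm{GSp}_{2n}(\overline{\mathbb Q}_\ell)$$
be the associated representation, normalized so that its similitude is the cyclotomic character $\varepsilon$. Let $\bar\rho$ be its reduction, over $\overline{\mathbb F}_\ell$. The Bloch–Kato conjecture predicts that $\dim H^1_f(F,\rho)=\operatorname{ord}_{s=1/2}L(s,\Pi)$.

For $\gamma\in\Gamma_F$, let $a_1,\dots,a_{2n}$ be the eigenvalues of $\bar\rho(\gamma)$, and consider the ordered pairs $(i,j)$ with $a_i=\varepsilon(\gamma)a_j$. Call $\gamma$ *generic* if there is no such pair. Call $\gamma$ *admissible* if there is exactly one, and it has $a_j=1$.

**Theorem A.** *Assume:*

**(D)** *Either $dn(n+1)/2$ is even, or the $L$-parameter of $\Pi_v$ at some finite place contains an irreducible symplectic representation with odd multiplicity (for example, $\Pi_v$ is square-integrable).*

*Assume also that $\ell>2n$ and that:*

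- **(I1)** *$\bar\rho$ is irreducible and is not induced from a proper subgroup;*
- **(I2)** *some element of the commutator subgroup of $\bar\rho(\Gamma_F)$ has distinct eigenvalues;*
- **(I3)** *for some prime $p$ split completely in $F$, $\bar\rho$ is unramified with generic Frobenius at every place above $p$;*
- **(I4)** *$\Gamma_F$ contains an admissible element.*

*If $L(\frac12,\Pi)\neq0$, then $H^1_f(F,\rho)=0$.*

**Corollary B.** *Let $\pi$ come from a non-CM Hilbert newform over $F$ with even weights $\ge2$ and trivial central character. Suppose that $dn(n+1)/2$ is even, or that some $\pi_v$ is a twist of Steinberg. If $L(\frac12,\mathrm{Sym}^{2n-1}\pi)\ne0$, then $H^1_f(F,(\mathrm{Sym}^{2n-1}\rho_\pi)(1-n))=0$ for all but finitely many $\ell$.*

**Corollary C.** *Let $A/\mathbb Q$ be an elliptic curve. Suppose that $j(A)\notin\mathbb Z$ or that $n\equiv0,3\pmod 4$. If $L(\mathrm{Sym}^{2n-1}A,n)\neq0$, then*
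$$H^1_f\big(\mathbb Q,(\mathrm{Sym}^{2n-1}V_\ell A)(1-n)\big)=0$$
*for every $\ell>4n$ at which the mod $\ell$ representation of $A$ is surjective. For semistable $A$ this means every $\ell>4n$.*

### Previous results

The case $n=1$ goes back to Kolyvagin, Kato, Bertolini–Darmon [BD] and Nekovář [Ne].

For $n=2$ and $F=\mathbb Q$, Loeffler–Zerbes [LoZ] treat ordinary primes and H. Wang [Wan] treats symmetric cubes of elliptic curves. Sweeting [Sw] treats the lowest weight without ordinarity, assuming a local transfer as in (D).

In higher rank, [LTXZZ] and Peng [Pe] treat conjugate self-dual representations of lowest weight over CM fields; see also [CZ]. To apply such results to $\Pi$ one needs a nonvanishing quadratic twist, which is not known to exist. Peng states the vanishing for odd symmetric powers of elliptic curves over totally real fields as a conjecture. He reduces it to a conjecture on orthogonal Gross–Prasad periods with trivial coefficients, which he expects his thesis to prove for $F=\mathbb Q$. That thesis is described in [PW] as covering a large family of self-dual representations. I have not been able to consult it, and it may overlap with Theorem A in the lowest weight.

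To my knowledge, Theorem A is the first result of this kind that allows every regular weight in every rank. It holds over every totally real field. It imposes no condition on $\Pi$ at $\ell$ and none on the residual ramification, and it needs no supercuspidal place. I do not remove (D) or the image hypotheses.

### Method

We construct ramified classes by level raising, as in [BD]. From [Sw] we take three ideas: Kudla cycles on orthogonal Shimura varieties with nodal reduction, the use of an adjoint Selmer group in place of an $R=\mathbb T$ theorem, and an auxiliary even orthogonal subgroup. Derived special cycles appear in a reciprocity law in [CZ]. Proposition 3.1 is a Burger–Sarnak argument in the spirit of [Pe]. The new steps are these.

1. The intersection numbers of Kudla cycles with supersingular components are the Fourier coefficients of $T(\mathfrak q)$ applied to a fixed Siegel cusp form of genus $n-1$ (Lemma 3.3 and Proposition 4.3).
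2. We force that form to ramify at one auxiliary place. This keeps the valuation of its $T(\mathfrak q)^2$-eigenvalue bounded along a sequence of level-raising primes (Lemma 3.2).
3. We bound the ramification from below by pairing two cycles with each other (Proposition 6.1). No form of Ihara's lemma is needed.

## 2. Automorphic and Galois-theoretic inputs

Frobenius elements are arithmetic. Let $E/\mathbb Q_\ell$ be a large finite extension, with integers $O$, uniformizer $\varpi$, and valuation $\mathrm{val}(\varpi)=1$. Let $\rho_O$ be a stable lattice in $\rho$, and put $\rho_j=\rho_O/\varpi^j$.

**(2.1) Galois representations** [BLGGT, Ca]. Regular algebraic essentially self-dual cuspidal representations over $F$ have Galois representations. These are de Rham, and are pure and compatible with local Langlands at every finite place. By purity, $H^1(F_v,\rho)=0$ for $v\nmid\ell$, and $H^1_g=H^1_f$ for both $\rho$ and its adjoint.

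**(2.2) Classification** [Ar, Is, Sh]. Discrete automorphic representations of $\mathrm{Sp}_{2m}$, and of inner forms of $\mathrm{SO}_{2n+1}$, have Arthur parameters, compatibly with infinitesimal characters. For an inner form of $\mathrm{SO}_{2n+1}$ and a cuspidal parameter $\Pi'$, the representations with that parameter are the members of the global $L$-packet, each with multiplicity one. A tempered packet on the nonsplit $p$-adic form is nonempty exactly when the parameter contains an irreducible symplectic representation with odd multiplicity. The foundations of this classification are completed in [AGIKMS, HD].

**(2.3) Cuspidal support** [Mo]. The extended cuspidal support of a member of a $p$-adic Arthur packet of $\mathrm{Sp}_{2m}$ is the Weil group representation underlying the parameter.

**(2.4) Adjoint Selmer group** [Th, Theorem 6.2]. If $\rho$ is irreducible over $F(\mu_{\ell^\infty})$, then $H^1_f(F,\mathfrak{sp}(\rho))=0$. The hypothesis holds here. Indeed, by (I1) and Clifford theory $\bar\rho$ is isotypic on the commutator subgroup, so by (I2) it is irreducible there.

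**(2.5) Limits** [Liu]. Suppose every finite quotient of a local $\ell$-adic lattice is a subquotient of a semistable representation with Hodge–Tate weights in a fixed interval. Then the lattice is semistable.

Other inputs are stated where they are used. We now assume all the hypotheses of Theorem A, including $L(\frac12,\Pi)\ne0$, and put $m=n-1$.

## 3. An auxiliary Siegel cusp form

Choose a totally positive definite quadratic space $(V,Q)$ over $F$ of dimension $2n+1$, and put $G=\mathrm{SO}(V)$. We can take $G$ split at every finite place, except at the place named in (D) when $dn(n+1)/2$ is odd. By (2.2), $G$ has an automorphic representation $\sigma$ with parameter $\Pi$.

For $0\neq x\in V$, put $W=x^\perp$ and $G_W=\mathrm{SO}(W)$, and let $\eta$ be the discriminant character of $W$. For a form $f$ on $G$ and $\varphi\in\mathcal S(W(\mathbb A)^m)$, define
$$\theta_W(f,\varphi)(g)=\int_{[G_W]}f(h)\sum_{y\in W^m}(\omega(g)\varphi)(h^{-1}y)\,dh,\qquad g\in \mathrm{Sp}_{2m}(\mathbb A).$$
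Here $\omega$ is the Weil representation for the standard additive character $\psi$. Archimedean Schwartz functions are always polynomials times the Gaussian.

By (I4), there is a place $\mathfrak r\nmid2\ell$ at which $\Pi$ is unramified, $V$ has a self-dual lattice, and Frobenius is admissible. Fix unitary characters $\chi_1,\dots,\chi_m$ of $F_{\mathfrak r}^\times$ whose restrictions to the units have distinct orders greater than $2m$. Let $\mathfrak s$ be the Bernstein component of $\mathrm{Sp}_{2m}(F_{\mathfrak r})$ containing $\mathrm{Ind}(\chi_1,\dots,\chi_m)$.

**Proposition 3.1.** *There are $x$, $f\in\sigma$ and a factorizable $\varphi$ such that $\eta$ is unramified and nontrivial at $\mathfrak r$, $\varphi_{\mathfrak r}$ lies in the $\mathfrak s$-component, and $\theta_W(f,\varphi)(1)\ne0$.*

*Proof. Local step.* Choose $x_0\in V_{\mathfrak r}$ of unit norm such that $W_0=x_0^\perp$ has nonsquare discriminant. Put $G_0=\mathrm{SO}(W_0)$. The unitary principal series $\pi_0=\mathrm{Ind}(\chi_1,\dots,\chi_m;1)$ of $G_0$ is regular, hence irreducible. By Kudla's induction principle [Ku], $\mathcal S(W_0^m)$ has a quotient $\pi_0\boxtimes\tau_0$, where $\tau_0$ is an irreducible principal series in $\mathfrak s$.

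The local Gross–Prasad theorem [Wal] says that exactly one relevant member of a tempered Vogan packet has an invariant functional. The Vogan packet of $\sigma_{\mathfrak r}$ is a singleton, and so is the $L$-packet of $\pi_0$ on $G_0$. Hence $\mathrm{Hom}_{G_0}(\sigma_{\mathfrak r}\otimes\pi_0,\mathbb C)\ne0$. So there are $f_{\mathfrak r}\in\sigma_{\mathfrak r}$, a function $\varphi_1$ in the $\mathfrak s$-component of $\mathcal S(W_0^m)$, and a $G_0$-invariant functional $\lambda$ with $\lambda(f_{\mathfrak r}\otimes\varphi_1)\neq0$.

Let $J\subset G(F_{\mathfrak r})$ be a compact open subgroup that fixes $f_{\mathfrak r}$ and such that $J\cap G_0$ fixes $\varphi_1$. Define $\phi_{\mathfrak r}\in\mathcal S(V_{\mathfrak r}\times V_{\mathfrak r}^m)$ by
$$\phi_{\mathfrak r}\big(tkx_0,\;k(y+x_0c)\big)=\varphi_1(y)\qquad(t\in1+\mathfrak r\mathcal O_{\mathfrak r},\ k\in J,\ y\in W_0^m,\ c\in\mathcal O_{\mathfrak r}^m),$$
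and by zero elsewhere. The $G(F_{\mathfrak r})$-invariant functional
$$f\otimes\phi\longmapsto\int_{G_0\backslash G(F_{\mathfrak r})}\lambda\big(gf\otimes(g\phi)(x_0,\cdot)|_{W_0^m}\big)\,dg$$
takes $f_{\mathfrak r}\otimes\phi_{\mathfrak r}$ to a positive multiple of $\lambda(f_{\mathfrak r}\otimes\varphi_1)$. So $f_{\mathfrak r}\otimes\phi_{\mathfrak r}$ has nonzero image in $\Theta=(\sigma_{\mathfrak r}\otimes\mathcal S(V_{\mathfrak r}^n))_{G(F_{\mathfrak r})}$. Since $\sigma_{\mathfrak r}$ is tempered, $\Theta$ is an irreducible representation of $\mathrm{Mp}_{2n}(F_{\mathfrak r})$ [GS, Theorems 1.1 and 8.1].

*Global step.* Since $L(\frac12,\Pi)\ne0$, the global theta lift of $\sigma$ to $\mathrm{Mp}_{2n}$ is nonzero [GJS, Theorem 1.1]. As $\Theta$ is irreducible, the lift is nonzero on a pure tensor $f\otimes\phi$ with $\mathfrak r$-component $f_{\mathfrak r}\otimes\phi_{\mathfrak r}$.

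By weak approximation, this lift is nonzero at a point with trivial $\mathfrak r$-component. Translate $\phi$ at the other finite places, and differentiate it at infinity, where the lift is real analytic. We may then assume that
$$\int_{[G]}f(g)\sum_{\mathbf x\in V^n}\phi(g^{-1}\mathbf x)\,dg\ne0.$$
Unfold along the $G(F)$-orbits of the first entry $x$ of $\mathbf x$, and write the other entries as $y+xc$ with $y\in W^m$. We find $x$, $g\in G(\mathbb A)$ and $c\in F^m$ such that $\theta_W(gf,\varphi)(1)\ne0$, where
$$\varphi(y)=\phi\big(g^{-1}x,\;g^{-1}(y+xc)\big).$$
By construction, $\varphi_{\mathfrak r}$ is the transport of $\varphi_1$ along an isometry $W_{\mathfrak r}\cong W_0$. ∎

### Algebraic modular forms

Fix these data. Choose $K=\prod K_v\subset G(\mathbb A_f)$ fixing $f$, such that $K_W=K\cap G_W(\mathbb A_f)$ fixes $\varphi$. We take $K$ inside a principal congruence subgroup of level $4$, so it is neat.

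Choose an algebraic representation $\xi$ of $\mathrm{Res}_{F/\mathbb Q}G$ over $\mathbb Q$ whose complexification contains $\sigma_\infty$. Give it an invariant positive definite form. Put
$$M=\{f:G(\mathbb A_f)/K\to\xi\ :\ f(\gamma g)=\gamma f(g)\text{ for }\gamma\in G(F)\},$$
with the pairing $\langle f,f'\rangle=\sum_{g\in G(F)\backslash G(\mathbb A_f)/K}(f(g),f'(g))$. This pairing is positive definite, and we extend it bilinearly. Choose a $K_\ell$-stable lattice $\xi_O\subset\xi_E$ on which the form is integral. Let $M_O\subset M_E$ be the lattice defined by $g_\ell^{-1}f(g)\in\xi_O$.

Write $\mathrm{pr}$ for the projection to the $\Pi$-isotypic part of a Hecke module. Spherical Hecke operators of $G$ are self-adjoint, so on $M_{\mathbb C}$ the projection $\mathrm{pr}$ is orthogonal and commutes with complex conjugation.

For a fixed $v_0\in\xi_{\mathbb C}$, regard each $f\in M_{\mathbb C}[\Pi]$ as the automorphic form $g\mapsto(f(g_f),g_\infty v_0)$. By Proposition 3.1 we can choose $v_0$ so that $\theta_W(f,\varphi)(1)\ne0$ for some such $f$.

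The forms $\theta_W(f,\varphi)$ are cuspidal. Indeed, their constant terms and singular Fourier coefficients unfold to periods of translates of $f$ over groups $\mathrm{SO}(V_0^\perp)$ with $j=\dim V_0<n$. A nonzero such period would give $\sigma_{\mathfrak r}$ a nonzero theta lift to $\mathrm{Mp}_{2j}(F_{\mathfrak r})$. By [Ku], this would force a nonunitary character into the cuspidal support of the tempered unramified representation $\sigma_{\mathfrak r}$.

So these forms generate a finite sum of irreducible cuspidal representations $\tau$ of $\mathrm{Sp}_{2m}(\mathbb A)$. Each has $\tau_{\mathfrak r}\in\mathfrak s$. Each is holomorphic discrete series at infinity, because $\dim W=2m+2$ [KV]. Apply to $\varphi$ a suitable spherical Hecke operator of $\mathrm{Sp}_{2m}$ at finitely many unramified places. We may then assume that all these $\tau$ have the same unramified components, and still that $\theta_W(f,\varphi)(1)\ne0$ for some $f$.

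Let $S$ be the set of places above a finite set of primes, including those dividing $2\ell\,\mathrm{disc}(F)$, outside which all our data are unramified. Thus for $v\notin S$, the vector $x$ has unit norm and lies in a self-dual lattice with stabilizer $K_v$. Also $\varphi_v$ is the characteristic function of the $m$-th power of the intersection of this lattice with $W_v$.

By (2.1) and (2.2), $\tau$ has a semisimple Galois representation $\rho_\tau$ of dimension $2m+1$, unramified outside $S$. Its Frobenius eigenvalues are the Satake parameters $1,\beta_1^{\pm1},\dots,\beta_m^{\pm1}$.

**Lemma 3.2.** *There is an admissible $\gamma\in\Gamma_F$ with*
$$\det(1-\rho(\gamma))=0,\qquad\eta(\gamma)=-1,\qquad\det(1+\rho_\tau(\gamma))\ne0.$$

*Proof.* Let $\gamma_0$ be the prime-to-$\ell$ part of a Frobenius lift at $\mathfrak r$. It is admissible, and $\eta(\gamma_0)=-1$. The eigenvalues of $\rho(\gamma_0)$ are Teichmüller lifts, so one of them is $1$. These properties persist for $\gamma=\gamma_0u$ with $u$ in inertia at $\mathfrak r$.

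By (2.3), the semisimplification of $\rho_\tau$ at $\mathfrak r$ is $1\oplus\bigoplus_i(\chi_i'\oplus\chi_i'^{-1})$, where each $\chi'_i$ has order greater than $2m$ on inertia. The condition $\chi_i'(\gamma_0u)=-1$ holds for a proportion less than $1/(2m)$ of the elements $u$. So some $u$ avoids all $m$ conditions. ∎

### Fourier coefficients

Fix a totally positive definite $T\in\mathrm{Sym}_m(F)$ such that the $T$-th Fourier coefficient at $1$ of some $\theta_W(f,\varphi)$ is nonzero. Let $\Omega=\{y\in W^m:Q(y)=T\}$, where $Q(y)$ is the Gram matrix. Let $\mathcal W$ be the $\mathbb Q$-space of $G_W$-equivariant morphisms $\mathrm{Res}_{F/\mathbb Q}\Omega\to\xi$. For $\phi\in\mathcal S(W(\mathbb A_f)^m)^{K_W}$ and $w\in\mathcal W_{\mathbb C}$, put
$$z(\phi,w)=\sum_{h\in G_W(F)\backslash G_W(\mathbb A_f)/K_W}\ \sum_{y\in\Omega(F)}\phi(h^{-1}y)\,[h,w(y)]\in M_{\mathbb C}.$$
Here $[h,v]$ is supported on $G(F)hK$ and has value $v$ at $h$.

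The $T$-th coefficient at $1$ of $\theta_W(f,\varphi_\infty\otimes\phi)$ is $\langle f,z(\phi,w_0)\rangle$, where $w_0(y)$ is a constant multiple of $\int_{G_W(F_\infty)}\varphi_\infty(h^{-1}y)\,hv_0\,dh$. Therefore
$$z_0:=\mathrm{pr}\,z(\varphi_f,w_0)\neq0 .$$

Now let $\mathfrak q\notin S$ be a place of degree one with $\eta(\mathfrak q)=-1$, so that $F_{\mathfrak q}=\mathbb Q_q$. Let $L_W\subset W_{\mathfrak q}$ be the self-dual lattice with $\varphi_{\mathfrak q}=\mathbf 1_{L_W^m}$. For $y\in L_W^m$, let $k(y)$ be the dimension of the kernel of $y:\mathbb F_q^m\to L_W/qL_W$. Define
$$\Phi(y)=\begin{cases}\prod_{i=1}^{k(y)}(1-q^i)&\text{if }y\in L_W^m\text{ and }Q(y)\equiv0\bmod q,\\0&\text{otherwise,}\end{cases}$$
and put $t_{\mathfrak q}=\frac12\det(1+\rho_\tau(\mathrm{Frob}_{\mathfrak q}))$.

**Lemma 3.3.** *The number $t_{\mathfrak q}$ is real. The vector $t_{\mathfrak q}z_0$ is a $\overline{\mathbb Z}[1/q]$-linear combination of the vectors $\mathrm{pr}\,z(\varphi_f^{\mathfrak q}\otimes\Phi(\cdot\,a),w_0)$ with $a\in\mathrm{GL}_m(\mathbb Q_q)$.*

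*Proof.* The Siegel parabolic acts by
$$\omega(\mathbf n(b)\mathbf m(a))\phi(y)=\psi(\mathrm{tr}\,bQ(y))\,\eta(\det a)\,|\det a|^{m+1}\phi(ya).$$
Let $J_0=\mathrm{Sp}_{2m}(\mathbb Z_q)$. Let $J_1$ be its conjugate with upper right block in $q^{-1}\mathbb Z_q$ and lower left block in $q\mathbb Z_q$. Put $J_{01}=J_0\cap J_1$.

The cosets in $J_1J_0/J_0$ have the usual representatives $\mathbf n(b)\mathbf m(a)$. Here $a\mathbb Z_q^m=\mathbb Z_q^m+q^{-1}\Sigma$ for a subspace $\Sigma\subset\mathbb F_q^m$ of some dimension $j$, and $qb$ runs over $\mathrm{Sym}_{m-j}(\mathbb F_q)$ in the complementary variables. The element $\mathbf m(a)$ multiplies $\varphi_{\mathfrak q}$ by $(-1)^jq^{j(m+1)}$ and imposes $\Sigma\subset\ker y$. The sum over $b$ contributes $q^{(m-j)(m-j+1)/2}$ and imposes $Q(y)\equiv0$. The $q$-binomial theorem states that
$$\sum_j(-1)^jq^{j(j+1)/2}\binom kj_q=\prod_{i=1}^k(1-q^i).$$
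Hence
$$\sum_{g\in J_1/J_{01}}\omega(g)\varphi_{\mathfrak q}=q^{m(m+1)/2}\,\Phi. \tag{3.1}$$
In particular, $\Phi$ is $J_1$-invariant.

The operator $\sum_{J_0/J_{01}}\sum_{J_1/J_{01}}$ is self-adjoint. It is the square of the classical operator $T(q)$ of $\mathrm{GSp}_{2m}$, divided by the central element. So its eigenvalue on $\tau$ is
$$q^{m(m+1)/2}\prod_i(1+\beta_i)(1+\beta_i^{-1})=q^{m(m+1)/2}\,t_{\mathfrak q}.$$
Thus $t_{\mathfrak q}$ is real, and for all $f\in M_{\mathbb C}[\Pi]$,
$$t_{\mathfrak q}\,\theta_W(f,\varphi)=\sum_{g\in J_0/J_{01}}\theta_W(f,\varphi^{\mathfrak q}\otimes\omega(g)\Phi).$$
By the Iwasawa decomposition for $J_1$, each $g$ can be replaced by some $\mathbf n(b)\mathbf m(a)$. On $\Omega$, the function $\omega(g)\Phi$ is then $\Phi(\cdot\,a)$ times a root of unity and a power of $q$. Now take $T$-th coefficients. ∎

Once and for all, write $\varphi_f$ as a complex combination of finitely many $\mathbb Z$-valued $K_W$-invariant functions $\phi_i$ that agree with $\varphi$ outside $S$. Write $w_0$ as a complex combination of finitely many $w_j\in\mathcal W$. Scale the $w_j$ so that $w_j(y_\ell)\in\xi_O$ whenever $y\in\Omega(\mathbb A_f)$ lies in the support of some $\phi_i$. Call the vectors
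$$z(\phi_i^{\mathfrak q}\otimes\Phi(\cdot\,a),w_j)\in M\cap M_O$$
the *special vectors at $\mathfrak q$*.

**Corollary 3.4.** *There is a constant $A_1$, independent of $\mathfrak q$, with the following property. If $t_{\mathfrak q}\ne0$, there are special vectors $z,z'$ at $\mathfrak q$ with*
$$\mathrm{val}\langle z',\mathrm{pr}\,z\rangle\le2\,\mathrm{val}(t_{\mathfrak q})+A_1.$$

*Proof.* By positivity, $\langle \bar z_0,z_0\rangle\neq0$. By Lemma 3.3 and its complex conjugate, $t_{\mathfrak q}^2\langle \bar z_0,z_0\rangle$ is a linear combination of the numbers $\langle z',\mathrm{pr}\,z\rangle$. The valuations of the coefficients are bounded below independently of $\mathfrak q$. ∎

## 4. The reciprocity law

Keep $\mathfrak q$ as above. Choose totally positive $\mu,u\in F$ that are units above $q$, except that $\mu$ is a uniformizer at $\mathfrak q$. Require also $u\equiv-Q(x)\bmod\mathfrak q$. Extend $Q$ to the orthogonal sum $U=V\oplus Fe$ by $Q(e)=u$. Then $(U_{\mathfrak q},Q)$ is the sum of $W_{\mathfrak q}$ and a hyperbolic plane.

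We give $U$ the form $\mu Q$. For this form, $U_{\mathfrak q}$ has nonsquare unit discriminant and no self-dual lattice. Let $U'$ be obtained from $U$ by changing the Hasse invariant at $\mathfrak q$ and changing the signature at one real place to $(2n,2)$. Identify $U'(\mathbb A_f^{\mathfrak q})$ with $U(\mathbb A_f^{\mathfrak q})$. Choose a neat level $K_U$, hyperspecial above $q$, such that the stabilizer of $e$ in $K_U^{\mathfrak q}$ is $K^{\mathfrak q}$.

Let $\mathscr S$ be the smooth integral model over $\mathcal O_{F,(\mathfrak q)}$ of the Shimura variety for $\mathrm{Res}_{F/\mathbb Q}\mathrm{SO}(U')$. It has relative dimension $2n$, and it is proper if $F\ne\mathbb Q$. A finite étale cover is of Hodge type and carries the Kuga–Satake scheme of the trace form of $U'$. Special endomorphisms descend to $\mathscr S$. We use the following facts. The global ones are in [MP, HP, LZ] for $F=\mathbb Q$, and in [Li] for general $F$.

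**(G1)** The scheme of special endomorphisms whose prime-to-$q$ realization lies in a given nonzero $K_U^q$-orbit is finite and unramified over $\mathscr S$. Étale locally it is a Cartier divisor.

**(G2)** The completion of $\mathscr S$ along its geometric supersingular locus is
$$\mathrm{SO}(U)(F)\backslash\mathcal N\times \mathrm{SO}(U)(\mathbb A_f^{\mathfrak q})/K_U^{\mathfrak q},$$
compatibly with special divisors. Here $\mathcal N$ is the GSpin Rapoport–Zink space modulo $q^{\mathbb Z}$. Its special divisors $\mathcal Z(y)$ are indexed by the nonzero $y\in U_{\mathfrak q}$.

**(G3)** [MP, Ok, HZZ] Suppose the norm of $y$ has valuation one at $\mathfrak q$. Then its divisor is smooth, except where the crystalline realization of $y$ spans the Hodge line modulo $q$. At such a point the completed local ring is
$$\breve{\mathbb Z}_q[[t_1,\dots,t_{2n}]]/(t_1t_2+\dots+t_{2n-1}t_{2n}-q).$$

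**(G4)** [HP, Theorem 6.3.1; LZhu, Theorem B] Let $\Lambda\subset U_{\mathfrak q}$ be a vertex lattice of type $2k+2$, meaning that $\Lambda\subset\Lambda^\vee$ and $\Lambda^\vee/\Lambda\cong\mathbb F_q^{2k+2}$. Then the scheme-theoretic intersection $\mathcal Z(\Lambda)=\bigcap_{y\in\Lambda}\mathcal Z(y)$ is smooth and projective of pure dimension $k$ over $\overline{\mathbb F}_q$, with two components. For $k=0$, its two points are the isotropic lines in $(\Lambda^\vee/\Lambda)\otimes\overline{\mathbb F}_q$.

**(G5)** [LZ, §7] Let $\Lambda$ have type $2n+2$, and let $y_1,\dots,y_n\in U_{\mathfrak q}$ be linearly independent. If $\Lambda+\sum\mathbb Z_qy_i$ is a vertex lattice of type $2k+2$, then $\mathcal Z(y_1)\cdots\mathcal Z(y_n)$ has degree $\prod_{i=1}^k(1-q^i)$ on each component of $\mathcal Z(\Lambda)$. Otherwise that lattice is not integral, and the intersection is empty.

Let $X\to\mathscr S$ be the scheme of (G1) for the orbit of $e$. It is regular and flat by (G3). By Witt's theorem, $X_F$ is a Shimura variety of dimension $2n-1$ for $G'=\mathrm{SO}(V')$, where $V'\subset U'$ is the complement of a vector of norm $\mu u$. The group $G'$ is nonsplit at $\mathfrak q$. At the other finite places it is identified with $G$, and the level is $K^{\mathfrak q}$.

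The supersingular completion of $X$ is $G(F)\backslash\mathcal Z(e)\times G(\mathbb A_f^{\mathfrak q})/K^{\mathfrak q}$. The lattice $\xi_O$ defines a local system on $X$, and prime-to-$q$ Hecke correspondences act on $X$. Write $X_s$ for the geometric special fibre, and call its singular points *nodes*.

### Nodes

For a $Q$-self-dual lattice $L\subset V_{\mathfrak q}$, the lattice $L\oplus\mathbb Z_qe$ is a vertex lattice of type $2n+2$. Put $D_L=\mathcal Z(L\oplus\mathbb Z_qe)\subset\mathcal Z(e)$. Restricting to these $n$-dimensional varieties and taking degrees gives a Hecke-equivariant map
$$\mathrm{inc}:H^{2n}(X_s,\xi_O(n))\to M_O.$$

Let $L_1\subset V_{\mathfrak q}$ be a $\mu Q$-integral lattice of index $q$ in its $\mu Q$-dual. Such lattices form a single $G(F_{\mathfrak q})$-orbit. If $L_1^\sharp$ is the $Q$-dual, then $L_1/L_1^\sharp$ is a split quadratic space of dimension $2n$. Its Lagrangians correspond to the $Q$-self-dual lattices $L\subset L_1$. Let $K^+$ be the stabilizer of $L_1$. Let $K^0\subset K^+$ be the subgroup of index two that preserves each family of Lagrangians.

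**Lemma 4.1.** *The nodes form the set $G(F)\backslash G(\mathbb A_f)/K^{\mathfrak q}K^0$. A node of $\mathcal Z(e)$ attached to $L_1$ lies on $D_L$ exactly when $L\subset L_1$. The tangent spaces of two such $D_L$ lie in the same ruling of the tangent cone exactly when their Lagrangians lie in the same family.*

*Proof.* Let $\mathbf L$ be the self-dual crystalline lattice at a node, with Frobenius $\mathbf F$. The lattices $\mathbf L+\mathbf F^{\pm1}\mathbf L$ contain $\mathbf L$ with colength one, and the Hodge line is the image of $q(\mathbf L+\mathbf F^{-1}\mathbf L)$. By (G3),
$$\mathbf L+\mathbf F^{-1}\mathbf L=\mathbf L+\breve{\mathbb Z}_q\,e/q.$$
Applying $\mathbf F$, which fixes $e$, shows that $\mathbf L+\mathbf F\mathbf L$ is the same lattice. So this lattice is $\mathbf F$-stable. The node is therefore supersingular, and lies on $\mathcal Z(\Lambda)$ for some $\Lambda$ of type $2$ with $e/q\in\Lambda^\vee$. Conversely, both points of such a $\mathcal Z(\Lambda)$ are nodes.

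These $\Lambda$ are the lattices $L_1\oplus\mathbb Z_qe$. An element of $K^+\smallsetminus K^0$ acts on $\Lambda^\vee/\Lambda$ by a reflection, so it swaps the two points. This proves the first two assertions.

Suppose the Lagrangians of $L$ and $L'$ meet in codimension one. By (G4), $D_L\cap D_{L'}$ is smooth of dimension $n-1$. So the two tangent spaces meet in codimension one, and hence lie in opposite rulings. Any two Lagrangians are joined by a chain of such steps. ∎

### Vanishing cycles

Nearby cycles on $X_s$ compute the cohomology of $X_{\bar F}$. For $F\neq\mathbb Q$ this follows from properness. For $F=\mathbb Q$ it is the theorem of Lan–Stroh [LS] for normalized models of Hodge type, which applies because $X$ is normal, flat, and finite over $\mathscr S$.

Fix an element $\iota$ of inertia at $\mathfrak q$ generating the maximal pro-$\ell$ quotient. Let $C$ be the sum over the nodes of the vanishing cohomology of $\xi_O(n)$. By [SGA7, Exp. XV], there is an exact sequence
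$$H^{2n-1}(X_{\bar F},\xi_O(n))\xrightarrow{\mathrm{can}}C\xrightarrow{\partial}H^{2n}(X_s,\xi_O(n))\to H^{2n}(X_{\bar F},\xi_O(n)). \tag{4.1}$$
There is also a map $\mathrm{var}:C\to H^{2n-1}(X_{\bar F},\xi_O(n))$ with $\mathrm{var}\circ\mathrm{can}=\iota-1$. All these maps are Hecke-equivariant.

With constant coefficients, each node contributes a free module of rank one to $C$. On the blow-up of $X_s$ at the node, $\partial$ of a generator becomes the difference of the two rulings of the exceptional quadric. So it has degree $\pm1$ on each smooth $n$-dimensional branch through the node, with the sign given by the ruling of the tangent space.

By Lemma 4.1, we can identify $C$ with the analogue of $M_O$ at level $K^{\mathfrak q}K^0$, with its pairing. Then $\delta=\mathrm{inc}\circ\partial:C\to M_O$ is the Hecke operator at $\mathfrak q$ that sends a node to $\sum_{L\subset L_1}\pm[L]$, with opposite signs on the two families. Decompose $C=C^+\oplus C^-$ under $K^+/K^0$. Then $\delta$ kills $C^+$, and its adjoint $\delta^*$ takes values in $C^-$.

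From now on suppose also that $\mathrm{Frob}_{\mathfrak q}$ is admissible. Put
$$N=\mathrm{val}\det(1-\rho(\mathrm{Frob}_{\mathfrak q})),$$
which is finite by purity.

**Lemma 4.2.** *There is $b\in\varpi^NO$ such that $\langle\delta c',\mathrm{pr}\,\delta c\rangle=b\,\langle c'^-,\mathrm{pr}\,c\rangle$ for all $c,c'\in C$.*

*Proof.* Let $B\subset P$ be a Borel subgroup and the parabolic with Levi $\mathrm{GL}_1^{n-1}\times\mathrm{SO}_3$. The group $K^+$ contains an Iwahori subgroup and representatives of the whole Weyl group. Also $P$ meets $K^+\smallsetminus K^0$. So $G(F_{\mathfrak q})=BK^+=PK^0$. The group $P\cap K^0$ projects onto an Iwahori subgroup $\mathrm{Iw}$ of $\mathrm{SO}_3$. Hence, for unramified characters $\lambda_i$,
$$\dim\mathrm{Ind}_P(\lambda_1,\dots,\lambda_{n-1};\upsilon)^{K^0}=\dim\upsilon^{\mathrm{Iw}}. \tag{4.2}$$
So an unramified principal series has one $K^0$-fixed line of each sign. For trivial $\upsilon$ there is only the $+$ line, and $\delta^*$ kills the spherical vector.

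The Satake transform of $\delta\delta^*$ lies in $\mathbb Z[q^{\pm1/2}][X_1^{\pm1},\dots,X_n^{\pm1}]$. We have just seen that it vanishes at $X_n=q^{1/2}$, so it is divisible by $X_n-q^{1/2}$. Exactly one eigenvalue of $\rho(\mathrm{Frob}_{\mathfrak q})$ is congruent to $1$, and we may take it to be $q^{1/2}X_n^{-1}$. So the eigenvalue $b$ of $\delta\delta^*$ on $\Pi$ lies in $\varpi^NO$.

The spherical space and the $-$ space of $\sigma_{\mathfrak q}$ are both lines. Hence $\delta^*\delta=b$ on $C_E^-[\Pi]$. ∎

### Special cycles

**Proposition 4.3.** *For each special vector $z$ at $\mathfrak q$, there is a class $Z\in H^{2n}(X,\xi_O(n))$ with $\mathrm{inc}(Z|_{X_s})=2z$. Its restriction to $X_F$ is the class of a codimension $n$ cycle with coefficients in $\xi_O$.*

*Proof.* Let $z=z(\phi^{\mathfrak q}\otimes\Phi(\cdot\,a),w)$. By weak approximation, we may take $a\in\mathrm{GL}_m(F)$, integral and invertible at the other places above $q$. For $y\in\Omega(\mathbb A_f^q)$, put
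$$y^\flat=\mu^{-1}(x+e,\;ya)\in U(\mathbb A_f^q)^n .$$
Let $\pi_y:Z_y\to X$ classify $n$-tuples of special endomorphisms with realization in $K^qy^\flat$. Its generic fibre has pure codimension $n$.

The scheme $Z_y$ is open and closed in the fibre product over $X$ of the $n$ schemes attached to the entries of $y^\flat$. Each of these is étale locally a Cartier divisor on $X$, because no entry is proportional to $e$. The product of their refined classes lies in $H^{2n}(Z_y,\pi_y^!O(n))$. The vector $w(y_\ell)$ is fixed by the stabilizer of $y^\flat$ in $K^q$, so it defines a section of $\xi_O$ on $Z_y$. Multiply by this section and push forward to $X$. Define $Z$ by summing over the $K_W^q$-orbits of $y$ in the support of $\phi^q$, with weights $\phi^q(y)$.

Pull $Z$ back to $D_L\times\{g\}$, where $g\in G(\mathbb A_f^{\mathfrak q})$. By (G2), the result is a sum over pairs $(x',y')=\gamma(x,y)$, with $\gamma\in G(F)$ and $y\in\Omega(F)$, such that $g^{-1}(x',y')$ lies in $K^{\mathfrak q}\cdot(x,\mathrm{supp}\,\phi^{\mathfrak q})$. Such a pair contributes the product of three factors:

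- the corresponding value of $\phi^{\mathfrak q}$;
- the vector $\gamma w(y)$;
- the intersection number on $D_L$ of the divisors of the entries of $\mu^{-1}(x'+e,\,y'a)$.

Put $\Lambda=L\oplus\mathbb Z_qe$, so that $\Lambda^\vee=q^{-1}\Lambda$. We have $Q(x'+e)\equiv0\bmod q$ by the choice of $u$. So the lattice generated by $\Lambda$ and these $n$ vectors is integral exactly when
$$x'\in L,\qquad y'a\in L^m,\qquad Q(y'a)\equiv0\bmod q.$$
In that case let $k$ be the corank of $y'a$ modulo $qL$. The vector $x'+e$ is independent of $y'a$ modulo $q\Lambda$, so the type is $2n+2-2(1+m-k)=2k+2$. By (G5), the intersection number on the two components of $D_L$ together is $2\prod_{i=1}^k(1-q^i)$. This is $2\Phi(y'a)$, computed for the lattice $L\cap x'^\perp$.

Finally, $K_{\mathfrak q}$ is transitive on the vectors of norm $Q(x)$ in its lattice. So the sum unfolds to the value of $2z$ at $(L,g)$. ∎

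## 5. The cohomology of $X$

Let $\mathbf T$ be the spherical Hecke algebra over $O$ at the places outside $S$ that do not divide $q$. Let $\mathfrak m$ be the maximal ideal of $\Pi$. Put
$$H=H^{2n-1}(X_{\bar F},\xi_O(n))_{\mathfrak m}.$$

**Proposition 5.1.** *After localization at $\mathfrak m$, the cohomology of $\xi_O$ on $X_{\bar F}$ agrees with the compactly supported cohomology. It is torsion-free and concentrated in degree $2n-1$.*

*Proof.* We first treat $\overline{\mathbb F}_\ell$-coefficients, at any deeper level at $\ell$.

There is a boundary only if $F=\mathbb Q$. Suppose $\mathfrak m$ occurs in the Borel–Serre boundary. By the usual argument [NT1, §§3–4], after shrinking the level at $S$, it comes from the cohomology of a proper Levi subgroup. That Levi has a factor $\mathrm{GL}_j$ with $j\in\{1,2\}$, whose centre acts through a finite ray class group. So there is a character $\chi$ of $\Gamma_{\mathbb Q}$ such that, for every $\gamma$, the eigenvalues of $\bar\rho(\gamma)$ can be listed as $a_i,\ \varepsilon(\gamma)/a_i$ $(1\le i\le n)$ with $a_1\cdots a_j=\chi(\gamma)$. On the commutator subgroup this gives $a_1=1$ or $a_1a_2=1$. Either way an eigenvalue is repeated, contradicting (I2). So the localized boundary cohomology vanishes.

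Yang and Zhu [YZ] prove the following for Shimura varieties of abelian type, when $\ell$ exceeds the Coxeter number. After localizing at a generic parameter at an odd unramified prime, $H^i$ vanishes below the middle degree and $H^i_c$ vanishes above it. Here the Coxeter number is $2n$, and (I3) with Chebotarev supplies the prime.

Now choose a cover $X'\to X$ that trivializes $\xi_O/\varpi^j$. By Hochschild–Serre, the localized boundary cohomology of $\xi_O/\varpi^j$ vanishes, and so does its localized cohomology in degrees below $2n-1$. We also get an injection
$$H^{2n-1}(X_{\bar F},\xi_O/\varpi^j)_{\mathfrak m}\hookrightarrow H^{2n-1}(X'_{\bar F},O/\varpi^j)_{\mathfrak m}\otimes\xi_O. \tag{5.1}$$
The same holds for the dual lattice, so Poincaré duality gives vanishing above the middle degree. Concentration in one degree modulo $\varpi$ implies torsion-freeness. ∎

Thus $H_E$ is interior cohomology, and comes from the discrete spectrum. Since $\bar\rho$ is irreducible, (2.1) and (2.2) show that every parameter $\Pi'$ occurring in $H$, $C_{\mathfrak m}$ or $M_{O,\mathfrak m}$ is cuspidal. The corresponding automorphic representations are then tempered, hence cuspidal.

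Let $\mathbb T$ be the image of $\mathbf T$ in $\mathrm{End}(H)$. It is reduced and finite flat over $O$. By [Car], it carries a representation $\rho_{\mathbb T}$ specializing to the $\rho_{\Pi'}$. Fix a Frobenius lift $\mathrm{Fr}$ at $\mathfrak q$. By admissibility, $1$ and $q$ are distinct simple eigenvalues of $\bar\rho(\mathrm{Fr})$. They lift to direct summands $\mathbb Te_1$ and $\mathbb Te_q$ of $\rho_{\mathbb T}$.

**Proposition 5.2.**

1. *Inertia at $\mathfrak q$ acts on $\rho_{\mathbb T}$ through its pro-$\ell$ quotient. The operator $\iota-1$ sends $e_1$ to $\nu e_q$, for a non-zero-divisor $\nu\in\mathbb T$, and kills the $\mathrm{Fr}$-stable complement of $\mathbb Te_1$. Moreover $\mathrm{Fr}\,e_1=e_1$.*
2. *$H\cong\rho_{\mathbb T}\otimes_{\mathbb T}H_0$ for some $\mathbb T$-module $H_0$.*
3. *Every $\Pi'$ occurring in the kernel of $\mathrm{var}$ on $C_{\mathfrak m}$ is unramified at $\mathfrak q$ and occurs in $M_{O,\mathfrak m}$.*

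*Proof.* (1) Inertia acts residually trivially, so it acts through its pro-$\ell$ quotient. Write $\rho_{\mathbb T}(\iota)=1+Y$. Then
$$(\mathrm{Ad}\,\mathrm{Fr}-q)Y=\sum_{i\ge2}\binom qiY^i.$$
Write $Y=Y_0+Y_1$, with $Y_0\in\mathrm{Hom}(\mathbb Te_1,\mathbb Te_q)$ and $Y_1$ in the stable complement. By admissibility, $\mathrm{Ad}\,\mathrm{Fr}-q$ is invertible on that complement. Since $Y_0^2=0$, the ideal $\mathfrak a$ generated by the entries of $Y_1$ satisfies $\mathfrak a\subset\mathfrak m\mathfrak a$. So $Y_1=0$.

As $G'$ is nonsplit at $\mathfrak q$, every $\Pi'$ in $H$ is ramified there, by (2.2). So $\nu$ is a non-zero-divisor. The eigenvalues of $\mathrm{Fr}$ on $e_q$ and $e_1$ then have ratio $q$. They also have product $q$, since each $\rho_{\Pi'}$ is symplectic. Hence they are $q$ and $1$.

(2) Fix $\Pi'$ in $H$ and work over $\overline{\mathbb Q}_\ell$. Consider the Lie algebra generated by the Galois conjugates of $\iota-1$ on $\rho_{\Pi'}$. By Clifford theory and (I1), it acts isotypically. It contains an operator of rank one, so it acts irreducibly. By [De, Lemme 5.11], it is $\mathfrak{sp}_{2n}$. Hence $\rho_{\Pi'}$ has Zariski dense image in $\mathrm{GSp}_{2n}$.

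The Eichler–Shimura relation holds with constant coefficients for Shimura varieties of Hodge type [Wu]. It therefore holds for each $X'$, and by (5.1) for $H$. It says that the characteristic polynomial of $\rho_{\Pi'}(g)$ annihilates $g$ on $H[\Pi']$, for Frobenius elements $g$ at almost all places of degree one. By Chebotarev, the same holds on the Zariski closure $\mathcal G$ of $\Gamma_F$ in $\mathrm{GSp}_{2n}\times\mathrm{GL}(H[\Pi'])$.

So the kernel $\mathcal U$ of $\mathcal G\to\mathrm{GSp}_{2n}$ is unipotent, and $\mathcal G=\mathcal U\rtimes\mathrm{GSp}_{2n}$. The weights of $H[\Pi']$ are weights of the standard representation, which is minuscule. So $H[\Pi']$ is a sum of standard representations of $\mathrm{GSp}_{2n}$.

In particular the centre acts trivially on $\mathrm{Lie}\,\mathcal U$. If this Lie algebra were nonzero, it would contain a nonzero vector $Y'$ of weight zero. For a torus element $t$ with distinct eigenvalues, $t\exp Y'$ would not be semisimple on $H[\Pi']$, although it is killed by a separable polynomial. Hence $\mathcal U=1$, and $H[\Pi']$ is a sum of copies of $\rho_{\Pi'}$.

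As $H$ is torsion-free, $\mathbb T[\Gamma_F]$ acts on $H$ through its quotient $\mathrm{End}(\rho_{\mathbb T})$. Morita equivalence gives (2).

(3) Suppose $\Pi'$ occurs in $C_{\mathfrak m}$ and is ramified at $\mathfrak q$. The argument for (1) shows that its parameter at $\mathfrak q$ is the sum of the Steinberg parameter of $\mathrm{GL}_2$ and unramified unitary characters $\lambda_i^{\pm1}$. Its packet on $G(F_{\mathfrak q})$ consists of the constituents of $\mathrm{Ind}(\lambda_1,\dots,\lambda_{n-1};\mathrm{St})$. By (4.2), these have one $K^0$-fixed line in total. Its packet on $G'(F_{\mathfrak q})$ consists of the constituents of the unramified principal series $\mathrm{Ind}(\lambda_1,\dots,\lambda_{n-1};1)$. This has nonzero fixed vectors under every compact open subgroup.

At the indefinite real place, the discrete series packet contributes $2n$ dimensions of middle cohomology for each copy of the relevant weight in $\xi$. All other local contributions to $C$ and to $H$ agree. So (2.2) gives
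$$\dim H[\Pi']\ge2n\dim C[\Pi'].$$
By (1) and (2), the operator $\mathrm{var}\circ\mathrm{can}=\iota-1$ has rank $\frac1{2n}\dim H[\Pi']$ on $H[\Pi']$. So $\mathrm{var}$ is injective on $C[\Pi']$.

A parameter in $C_{\mathfrak m}$ that is unramified at $\mathfrak q$ has a spherical local component there. So it occurs in $M_{O,\mathfrak m}$. ∎

## 6. Ramified classes

Let $v\mid\ell$. Up to unramified twist, only finitely many discrete series of Levi subgroups of $G(F_v)$ induce to representations with $K_v$-fixed vectors (Harish-Chandra). So there is a finite extension $F'_v/F_v$, independent of $\mathfrak q$, over which all the $\rho_{\Pi'}$ above are semistable. Their Hodge–Tate weights lie in an interval $[-h,h]$ that depends only on $\xi$.

Call a finite $O[\Gamma_{F_v}]$-module *good* if, over $F'_v$, it is a subquotient of a semistable representation with weights in $[-h,h]$. Call a class in $H^1(F_v,\rho_j)$ *good* if the corresponding extension of $O/\varpi^j$ by $\rho_j$ is good.

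Let $R$ be the universal ring for deformations of $\bar\rho$ that are unramified outside $S$, have good finite quotients above $\ell$, and satisfy $\mathrm{tr}(g)=\varepsilon(g)\,\mathrm{tr}(g^{-1})$. It is Noetherian and topologically generated by traces [Car]. Let $I$ be the kernel of the map $R\to O$ given by $\rho_O$.

By (2.5), a nonzero homomorphism $I/I^2\to O$ would give a nonzero class in $H^1_g(F,\mathfrak{sp}(\rho))$. This group vanishes by (2.1) and (2.4). So $I/I^2$ is finite. The Fitting ideal of $I$ annihilates $I$ and maps onto $\mathrm{Fitt}_O(I/I^2)\ne0$. We can therefore fix
$$\alpha\in R\quad\text{with}\quad\alpha I=0\quad\text{and}\quad\alpha(\Pi)\neq0,$$
where $\alpha(\Pi)$ is the image of $\alpha$ in $O$. This element does not depend on $\mathfrak q$.

**Proposition 6.1.** *There is a constant $A_2$ with the following property. Let $\mathfrak q\notin S$ have degree one, with admissible Frobenius, $\eta(\mathfrak q)=-1$ and $t_{\mathfrak q}\ne0$. Then there is a class $\kappa_{\mathfrak q}\in H^1(F,\rho_N)$ that is unramified outside $S\cup\{\mathfrak q\}$ and good above $\ell$, and such that $\kappa_{\mathfrak q}(\iota)$ generates an $O$-module of length at least*
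$$N-2\,\mathrm{val}(t_{\mathfrak q})-A_2.$$

*Proof. Step 1: Abel–Jacobi classes.* Take $z,z'$ from Corollary 3.4, and the corresponding classes $Z,Z'$ from Proposition 4.3. Apply to them an element of $\mathbf T$ that acts as the projector to the $\mathfrak m$-part on $M_O$ and on every term of (4.1). By Proposition 5.1, they become trivial on $X_{\bar F}$. So their restrictions to $X_s$ are $\partial c$ and $\partial c'$ for some $c,c'\in C_{\mathfrak m}$, and
$$\mathrm{pr}\,\delta c=2\,\mathrm{pr}\,z,\qquad \mathrm{pr}\,\delta c'=2\,\mathrm{pr}\,z'.$$

Let $\kappa\in H^1(F,H)$ be the Abel–Jacobi class of $Z$. The triangle $\xi_O\to R\Psi\to R\Phi$ of nearby and vanishing cycles maps to the triangle
$$R\Gamma(I_{\mathfrak q},R\Psi)\to R\Psi\xrightarrow{\iota-1}R\Psi,$$
by the identity in the middle and by $\mathrm{var}$ on the right. Comparing boundary maps gives
$$\kappa(\iota)\equiv\pm\,\mathrm{var}(c)\pmod{(\iota-1)H}. \tag{6.1}$$

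*Step 2: local conditions.* Let $v\notin S\cup\{\mathfrak q\}$. Then $H$ is unramified at $v$, and $H^1(F_v,H)$ is torsion by (2.1). Since $H$ is torsion-free, $\kappa$ is unramified at $v$.

Let $v\mid\ell$. Rationally, the extension defined by $\kappa$ is a subquotient of the sum of $E$ and $H^{2n-1}((X\smallsetminus|Z|)_{\bar F},\xi_E(n))$. On a finite étale cover, $\xi_E$ is a summand of a sum of Tate twists of the relative cohomology of powers of the Kuga–Satake scheme. The étale cohomology of any variety is de Rham [Ki], so the extension is de Rham. A de Rham extension of semistable representations is semistable. Hence the image of $\kappa$ under any Galois-equivariant $O$-linear map $H\to\rho_N$ is good at $v$.

*Step 3: the size of the residue.* The Hecke algebra of $M_{O,\mathfrak m}$ and the ring $\mathbb T/\nu$ are both quotients of $R$, finite over $O$. The natural map $\mathbf T\to R$ has dense image. So there is $\tilde\alpha\in\mathbf T$ with the same image as $\alpha$ in both. On $M_{O,\mathfrak m}$ it kills every eigensystem other than $\Pi$.

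The class of $\kappa(\iota)$ in $H/(\iota-1)H$ is killed by $\mathrm{Fr}-q$. By Proposition 5.2, it therefore equals $e_q\otimes\kappa_0$ for some $\kappa_0\in H_0/\nu$. The ring $R$ acts on $\alpha(H_0/\nu)$ through $R/I=O$. Since $\det(1-\rho_{\mathbb T}(\mathrm{Fr}))=0$, this module is killed by $\varpi^N$.

Let $j$ be the least integer $\ge0$ with $\varpi^j\alpha\kappa_0=0$. By (6.1), there is $h_1\in H$ such that
$$c_1=\varpi^j\tilde\alpha c-\mathrm{can}(h_1)\in\ker(\mathrm{var}).$$
By Proposition 5.2(3), $\tilde\alpha c_1$ is $\Pi$-isotypic. Also $\mathrm{pr}\circ\mathrm{can}=0$, because $\Pi$ is unramified at $\mathfrak q$ and so does not occur in $H$. Hence
$$\varpi^j\alpha(\Pi)^2\,\mathrm{pr}\,c=\tilde\alpha c_1\in C.$$
Pair this with $c'^-$ and apply Lemma 4.2:
$$4\varpi^j\alpha(\Pi)^2\langle z',\mathrm{pr}\,z\rangle=b\,\langle c'^-,\tilde\alpha c_1\rangle\in\varpi^NO.$$
By Corollary 3.4, $j\ge N-2\,\mathrm{val}(t_{\mathfrak q})-A_2$, where $A_2=A_1+2\,\mathrm{val}\,\alpha(\Pi)$.

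*Step 4: projection.* The ring $O/\varpi^N$ is self-injective. So there is an $O$-linear map $\lambda:\alpha(H_0/\nu)\to O/\varpi^N$ that is injective on $O\alpha\kappa_0$. The composite $\lambda\circ\alpha$ is $R$-linear, so it induces a Galois-equivariant map
$$H\to\rho_{\mathbb T}\otimes_{\mathbb T}H_0/\nu\to\rho_N.$$
Let $\kappa_{\mathfrak q}$ be the image of $\kappa$. Then $\kappa_{\mathfrak q}(\iota)=\lambda(\alpha\kappa_0)e_q$ generates a module of length $j$. ∎

## 7. Proofs of the main results

**Proof of Theorem A.** Suppose that $s\in H^1_f(F,\rho_O)$ is not torsion. By (2.1), after scaling we may assume that $s$ is locally trivial at every $v\in S$ with $v\nmid\ell$.

Let $\Delta$ be the image of $\rho\oplus\rho_\tau\oplus\eta$. Its Lie algebra is reductive, and acts on $\rho$ semisimply and without invariants. So the Lie algebra cohomology of $\rho$ vanishes, and $H^1(\Delta,\rho)=0$ by Lazard's comparison theorem. Hence $s$ is nonzero on the kernel of $\Gamma_F\to\Delta$. Its values there span $\rho$, by irreducibility. We can therefore multiply the element $\gamma$ of Lemma 3.2 by an element of this kernel so that also
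$$s(\gamma)\notin(\gamma-1)\rho.$$

By Chebotarev, choose a sequence of places $\mathfrak q\notin S$ of degree one, with Frobenius elements converging to $\gamma$ in $\Gamma_{F,S}$. After discarding finitely many terms, the following hold along this sequence:

- $\mathrm{Frob}_{\mathfrak q}$ is admissible and $\eta(\mathfrak q)=-1$;
- $N\to\infty$;
- $\mathrm{val}(t_{\mathfrak q})$ is bounded;
- the image of $s(\mathrm{Frob}_{\mathfrak q})$ in $\rho_O/(\mathrm{Frob}_{\mathfrak q}-1)\rho_O\cong O/\varpi^N$ has bounded valuation.

Fix $j\geq 1$. For $v\mid\ell$, the good classes in $H^1(F_v,\rho_i)$ form an inverse system of finite sets. Its limit lies in $H^1_f(F_v,\rho_O)$, by (2.5) and (2.1). So for $N$ large, every good class modulo $\varpi^N$ reduces modulo $\varpi^j$ into the image of $H^1_f(F_v,\rho_O)$.

Take such a $\mathfrak q$, and pair $s$ with $\kappa_{\mathfrak q}$ modulo $\varpi^j$ by local Tate duality. The local pairing vanishes at every place other than $\mathfrak q$:

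- outside $S\cup\{\mathfrak q\}$, both classes are unramified;
- at $v\in S$ with $v\nmid\ell$, the class $s$ is trivial;
- above $\ell$, the subgroup $H^1_f$ is isotropic;
- at infinity, the cohomology vanishes because $\ell$ is odd.

By global reciprocity, the pairing vanishes at $\mathfrak q$ too. But there the unramified subgroup and the singular quotient of $H^1(F_{\mathfrak q},\rho_j)$ are free of rank one over $O/\varpi^j$, and are perfectly paired. The class of $s$ in the first has bounded valuation by the choice of $\mathfrak q$. The class of $\kappa_{\mathfrak q}$ in the second has bounded valuation by Proposition 6.1. Both bounds are independent of $j$, so the pairing is nonzero for large $j$. This contradiction proves the theorem. ∎

**Proof of Corollaries B and C.** The representation $\Pi=\mathrm{Sym}^{2n-1}\pi$ is automorphic and cuspidal [NT2]. It is regular algebraic of symplectic type, and it satisfies (D). Suppose that $\ell>4n$ and that $\bar\rho_\pi(\Gamma_F)$ contains a conjugate of $\mathrm{GL}_2(\mathbb F_\ell)$. This holds for almost all $\ell$ [Ne, Appendix B]. For semistable elliptic curves over $\mathbb Q$, the image condition holds for all $\ell\ge11$, by Mazur's theorem.

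*(I1).* The group $\mathrm{SL}_2(\mathbb F_\ell)$ acts irreducibly on $\mathrm{Sym}^{2n-1}$. It is generated by elements of order $\ell>2n$, so it cannot permute a decomposition nontrivially.

*(I2) and (I4).* Let $\zeta$ generate $\mathbb F_\ell^\times$. The element $\mathrm{diag}(\zeta,\zeta^{-1})$ gives (I2). The element $\mathrm{diag}(\zeta^{n-1},\zeta^n)$ acts on $\bar\rho$ with eigenvalues $1,\zeta,\dots,\zeta^{2n-1}$ and similitude $\zeta^{2n-1}$. So it is admissible.

*(I3).* If $F=\mathbb Q$, the scalar $\zeta$ is generic. In general, let $F^c$ be the Galois closure of $F$. Let $F_1$ be the Galois closure over $\mathbb Q$ of the field cut out by the projective representation of $\bar\rho_\pi$. For large $\ell$, Dickson's theorem shows that $\mathrm{Gal}(F_1/F^c)$ is a subdirect product of groups $\mathrm{PSL}_2$ and $\mathrm{PGL}_2$ over finite fields. Its abelianization then has exponent at most $2$, so $\mu_\ell\not\subset F_1$ for large $\ell$. Take a large prime $p\not\equiv1\pmod\ell$ that splits completely in $F_1$. Every Frobenius above $p$ acts on $\bar\rho$ by a scalar, and so is generic. ∎
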